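\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\A}{\mathsf A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\w}{\mathsf w}
\newcommand{\tp}{\theta^{\mathrm p}}
\newcommand{\td}{\theta^{\mathrm d}}
\newcommand{\tc}{\theta^{\mathrm c}}
\newcommand{\uin}{u^{\mathrm{in}}}
\newcommand{\uout}{u^{\mathrm{out}}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Construction of non-conservative solutions to the 2D and 3D Euler equations in $H^\beta$ for $\beta<2/3$}
\author{Claude}
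\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $\beta<2/3$, we construct weak solutions in $C^0_tH^\beta_x$ of the incompressible Euler equations on $\T^2$ and $\T^3$ that do not conserve energy. On $\T^2$ the exponent is optimal, and the solutions can join any two mean-free velocity fields with bounded vorticity. Earlier constructions stop below $\beta=1/2$. The building block is a small, fast Chaplygin dipole, which is steered many times around a closed curve by shedding vorticity.
\end{abstract}

\section{Introduction}

We consider the incompressible Euler equations
\begin{equation}\label{e:euler}
\partial_tu+\dv(u\otimes u)+\nabla\mathsf p=0,\qquad \dv u=0
\end{equation}
on $\T^n=(\R/\mathbb Z)^n$, $n=2,3$. A weak solution is a field $u\in C^0_tL^2_x$ that satisfies \eqref{e:euler} in distributions. We ask how many derivatives in $L^2$ a weak solution can have while failing to conserve energy. The commutator argument of \cite{CET}, as refined in \cite{CCFS}, gives conservation in $L^3_tB^{1/3}_{3,s}$ for $s<\infty$, in any dimension. By Sobolev embedding, this covers $C^0_tH^\beta$ for $\beta\ge2/3$ if $n=2$, and for $\beta\ge5/6$ if $n=3$.

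The first non-conservative solutions are due to Scheffer \cite{Sch} and Shnirelman \cite{Shn}. The convex integration method of De Lellis and Sz\'ekelyhidi \cite{DS} led to examples in $C^{1/3-}$, by Isett \cite{Ise} for $n=3$ and by Giri and Radu \cite{GR} for $n=2$. In the Sobolev scale, Buckmaster, Masmoudi, Novack and Vicol \cite{BMNV} reached $C^0_tH^{1/2-}$ for $n=3$; see also \cite{NV,GKN}. Khor and Miao \cite{KM} solved the Cauchy problem in $C^0_tH^\beta$ for small $\beta$, and drew attention to the distance between these results and the conservation threshold. To our knowledge, no non-conservative solution in $C^0_tH^\beta$ with $\beta>1/2$ was known in either dimension.

\begin{thm}\label{t:main}
Let $\beta<2/3$ and $T>0$. Let $\uin,\uout$ be divergence-free, mean-free vector fields on $\T^2$ with bounded vorticity. Then \eqref{e:euler} has a weak solution $u\in C^0([0,T];H^\beta(\T^2))$ with $u(0)=\uin$ and $u(T)=\uout$.
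\end{thm}

Join $0$ to a non-zero field and back, extend by zero in time, and for $n=3$ append a zero third component. This gives:

\begin{cor}\label{c:main}
Let $n\in\{2,3\}$ and $\beta<2/3$. There is a non-zero weak solution $u\in C^0(\R;H^\beta(\T^n))$ with compact support in time. In particular, all weak solutions in $C^0_tH^\beta(\T^2)$ conserve energy if and only if $\beta\ge2/3$.
\end{cor}

This settles the question in two dimensions. In three dimensions it raises the known exponent from $1/2$ to $2/3$. Our 3D solutions do not depend on $x_3$, and we do not reach the range $2/3\le\beta<5/6$. We also do not prescribe the energy profile or make it monotone.

Theorem \ref{t:main} shows that every smooth datum on $\T^2$ has infinitely many solutions in $C^0_tH^\beta$. Related results on the Cauchy problem concern lower regularity or special data. Wiedemann \cite{Wie} constructed weak solutions for all $L^2$ data, and Demmel and Wiedemann \cite{DW} recently made them admissible. Cheskidov, Zeng and Zhang \cite{CZZ} obtained non-unique dissipative solutions in $C^0_tL^2$ from a class of almost Lipschitz data. Choi \cite{Cho}, Coiculescu \cite{Coi}, and Hou, Qin, Song and Zhang \cite{HQSZ} proved unforced non-uniqueness in the plane for particular data with unbounded vorticity in $L^p$. Their solutions lie on the conservative side of the threshold.

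\section{Outline of the iteration scheme}

We identify $\R^2$ with $\mathbb C$ and write $Kf=\frac{ix}{2\pi|x|^2}*f$ for the planar velocity induced by a vorticity $f$. Let $\cP$ be the span of $1,x_1,x_2,|x|^2$. A bounded, compactly supported function is \emph{balanced} if it is orthogonal to $\cP$. Fix four bounded functions supported in $B_{1/8}$ and dual to this basis. Translated and scaled to a ball $B_r(x_0)$, they define a linear map $f\mapsto\Pi f$ on functions supported in that ball, such that
\[
f-\Pi f\text{ is balanced},\qquad \supp\Pi f\subset B_{r/8}(x_0),\qquad r^2\|\Pi f\|_\infty\le C\|f\|_1 .
\]

By Yudovich's theorem \cite{Yud}, \cite[Chapter 8]{MB}, bounded vorticity on $\T^2$ generates a unique global solution, whose vorticity is transported by a measure-preserving flow. We regard the mean-free velocity $u$ as a periodic field on $\R^2$. We keep its vorticity as the periodisation of a finite sum of \emph{components}. These are bounded, compactly supported functions on $\R^2$, each transported by $u$. At finitely many times we allow two operations:
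\begin{itemize}
\item a \emph{regrouping} replaces some components by others with the same sum, and has no effect on $u$;
\item a \emph{kick} deletes a balanced component $\theta$. Its \emph{size} is $\sup\{\int\theta\varphi:\|\nabla^2\varphi\|_\infty\le1\}$.
\end{itemize}
We call the result a \emph{kicked flow}, and take it right-continuous in time.

A \emph{protocol} is a rule that is handed one component $\theta_0$. It performs finitely many operations on the components descending from $\theta_0$, chosen using only the past of the flow, and then stops. We write
\[
\theta(t)=\text{the sum of its components},\qquad v=K\theta,\qquad b=u-v .
\]
Other protocols may be acting on other components at the same time. Their influence is contained in the \emph{external field} $b$.

\subsection{Parameters and the main iterative proposition}

Fix $\beta\in(\frac12,\frac23)$ and put
\[
\sigma=\frac{2-3\beta}{100}<\frac1{200},\qquad \delta=10^{-4}\sigma,\qquad p=\frac1\delta,\qquad q=\frac p{p-1}.
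\]
Constants in $\lesssim$ and $\sim$ depend only on $\beta$. We write $A\ll B$ if $A\lesssim\eps^cB$ for some $c=c(\beta)>0$. No constant depends on the index $k$ below.

A protocol is run on a ball $B_r(x_0)$ with a time unit $\tau$, and its clock starts at $t=0$. Its \emph{centre} $\xi(t)$ is defined by $\xi(0)=x_0$ and by letting $\dot\xi$ be the mean of $b(t)$ over $B_r(\xi)$.

\begin{prop}\label{p:main}
There is $\eps_0>0$ such that for each integer $k\ge0$ and each $0<\eps\le\eps_0$ there is a protocol $\A_k(\eps)$ with the following property. Put $\eta=\eps^{\delta/2}$. Suppose that $\theta_0$ is balanced and
\begin{equation}\tag{H1}
\supp\theta_0\subset B_r(x_0),\qquad\|\theta_0\|_1\le\eps r^2/\tau,\qquad\|\theta_0\|_\infty\le1/\tau .
\end{equation}
Suppose also that, for $0\le t<t^*$ and while the protocol runs,
\begin{equation}\tag{H2}
\|\nabla b(t)\|_{L^p(B_{(2+\eta)r}(\xi(t)))}\le r^{2/p}/\tau .
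\end{equation}
Then for $0\le t\le t^*$ and while the protocol runs:
\begin{enumerate}
\item[\textup{(C1)}] $\supp\theta(t)\subset B_{(1+\eta)r}(\xi(t))$, and $\big|\int_0^tv(t',x(t'))\,dt'\big|\le\eta r$ along every trajectory of $u$;
\item[\textup{(C2)}] $\|v(t)\|_q\le\eps^{1-\sigma/2}r^{1+2/q}/\tau$;
\item[\textup{(C3)}] $\|v(t)\|_{\dot H^\beta}\le\eps^\sigma r^{2-\beta}/\tau$;
\item[\textup{(C4)}] the kicks made so far have total size at most $2^{-k}\eps r^4/\tau$;
\item[\textup{(C5)}] the protocol stops no later than $t=\eps^\sigma\tau$. At that moment $\theta$, now called the \emph{residue}, satisfies $\supp\theta\subset B_{(1/4+\eta)r}(\xi)$ and $\|\theta\|_\infty\le\eps^{1+\sigma/2}/\tau$.
\end{enumerate}
\end{prop}

Note that $\theta(t)$ always has mean zero, and that only (C4) depends on $k$. If (H2) fails, we simply let the protocol stop. This never happens below.

\subsection{Proof of Theorem \ref{t:main} using Proposition \ref{p:main}}

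By time reversal we may assume $\uout=0$. Since $\beta\in(\frac12,\frac23)$ is arbitrary, it suffices to find a solution that is continuous in $H^{\beta'}$ for every $\beta'<\beta$.

Suppose that at some time the vorticity satisfies $\|\omega\|_\infty\le a$. Define a symmetric trace-free matrix field by
\[
\widehat S(m)=-\frac{\widehat\omega(m)}{2\pi^2|m|^4}\Big(m\otimes m-\tfrac12|m|^2\Id\Big),\qquad m\in\mathbb Z^2\setminus\{0\}.
\]
Then $\dv\dv S=\omega$ and $\|S\|_{C^1}\lesssim a$. Fix functions $\chi_i\in C_c^\infty(B_{1/40}(x_i))$, $1\le i\le J$, whose periodisations sum to $1$. Take as components $f_i=\dv\dv(\chi_iS)$. They are balanced because $S$ is trace-free, and $\|f_i\|_\infty\lesssim a$.

Given $\tau>0$, put $\eps=C_0a\tau$, where $C_0$ is a large constant, and suppose $\eps$ is small. For $i=1,\dots,J$ in turn, run $\A_k(\eps)$ on $B_{1/20}(x_i)$ with time unit $\tau$, handing it the current value of $f_i-\Pi f_i$.

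The components outside the running protocol have total supremum $\lesssim a$. The periodic and planar Biot--Savart kernels differ by a function that is smooth on $(-1,1)^2$. So (C2) and \eqref{b:dual} show that, on the unit square centred at $x_i$,
\[
\|b\|_{W^{1,p}}\lesssim a+\eps^{1-\sigma/2}/\tau\ll1/\tau .
\]
By continuity, (H2) persists. By (C1) and periodicity, each run moves every trajectory by $\ll1$. Hence $f_i$ is still supported in $B_{1/20}(x_i)$ when its turn comes, and (H1) holds by the choice of $C_0$.

The $J$ runs take time $\lesssim\eps^\sigma\tau$, during which $\|u\|_{L^1(\T^2)}\lesssim\eps^{1-\sigma/2}/\tau$. By \eqref{b:weak}, $\|\Pi f_i\|_\infty\lesssim a\eps^{1+\sigma/2}$ when $f_i$ is used. Together with (C3)--(C5), this gives
\[
\|\omega\|_\infty\lesssim a\eps^{\sigma/2}\ \text{at the end},\qquad
\|u\|_{H^\beta}\lesssim a+\eps^\sigma/\tau\ \text{throughout},
\]
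and the kicks have total size $\lesssim2^{-k}a$.

Choose $a_0>\|\operatorname{curl}\uin\|_\infty$. Apply this procedure with $a_m=4^{-m/\sigma}a_0$ and $\tau_m=2^{-m}\tau_0$ for $m=0,\dots,k-1$, and then let the flow evolve freely. If $\tau_0$ is small, independently of $k$, the $m$th application ends with $\|\omega\|_\infty\le a_{m+1}$, and the total time is less than $T$. The numbers $(C_0a_m\tau_m)^\sigma/\tau_m$ are bounded. So we obtain kicked flows $u^k$ that are uniformly bounded in $L^\infty([0,T];H^\beta)$, with $\|u^k(T)\|_{H^\beta}\to0$. For smooth divergence-free $\Phi$,
\[
\int u^k(t)\cdot\Phi=\int\uin\cdot\Phi+\int_0^t\!\!\int u^k\otimes u^k:\nabla\Phi+O\big(2^{-k}\|\nabla\Phi\|_\infty\big)
\]
uniformly in $t$. By the Arzel\`a--Ascoli argument, a subsequence converges in $H^{\beta'}$, uniformly in $t$, to a continuous limit. This limit is the required solution. \hfill$\square$

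\subsection{Sketch for Proposition \ref{p:main} and organisation of paper}

The protocol $\A_0(\eps)$ deletes $\theta_0$ at once. We build $\A_{k+1}$ from copies of $\A_k$.

In Section \ref{s:prep}, copies acting in parallel on small balls replace $\theta_0$ by a mollification $f$. We then cancel $f$ using the dipoles of Section \ref{s:dipole}. A dipole with impulse $P$ and net circulation $P\kappa$ moves along a curve of curvature $\kappa$. To follow a closed curve it must shed circulation, so each lap leaves a wake $-P\,d\kappa$. In Section \ref{s:wake} we use many laps on many curves to build a wake that is weakly close to $-f$. Further copies of $\A_k$ travel with the dipole and repair it once per turnover time. In Section \ref{s:close} we mollify the wake. What remains is smaller than $\theta_0$ in $L^1$, and is handed to one last copy of $\A_k$.

Here is where $2/3$ comes from. A dipole of radius $d$ has energy $(P/d)^2$, which must be about $\eps$ for the wake to be built in unit time. In one turnover the surrounding strain deforms the dipole by a relative amount $d^3/P$. This must not exceed $\eps$ if $\A_k(\eps)$ is to repair it. So $d\approx\eps^{3/4}$, and the $H^\beta$ norm of the dipole is $Pd^{-1-\beta}\approx\eps^{1/2-3\beta/4}$. This is small exactly when $\beta<2/3$.

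\subsection{Comparison with earlier work}

The following heuristic explains the exponent $1/2$ in \cite{BMNV,NV}. Cancelling a stress $R$ by oscillations of frequency $\lambda$ leaves a new stress of size $\lambda^{-1}\|\dv R\|_{L^1}$. So $\|\dv R\|_{L^1}$ does not decrease along the iteration. But this quantity tends to zero for mollifications of a solution in $C^0_tH^\beta$ with $\beta>1/2$. In our scheme the impulse of a dipole is supplied once and used for many laps. Its transfer to the surrounding fluid is done by the Euler dynamics and not by an error term.

Several ideas are borrowed. Replacing impulsive forces by impulsive forces at finer scales goes back to Shnirelman \cite{Shn}. Bru\`e, Colombo and Kumar introduced Lamb--Chaplygin dipoles of varying radius as building blocks for Euler flows \cite{BCKa}, and used small, fast blobs as carriers for the transport equation \cite{BCKb}. Dipoles that move on circles are due to Chaplygin; see \cite{MvH}. The new ingredients are the steering, the use of the wake as the main term, and the feedback scheme of Proposition \ref{p:main}.

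\section{Initial preparations: standing bounds and mollification}\label{s:prep}

\subsection{Standing bounds}

Assume Proposition \ref{p:main} for $k$ and all $\eps\le\eps_0$. Below we use only that the components are transported by $u$. So we may rescale to $r=\tau=1$ and pass to the frame in which $\xi\equiv0$. By (H2) and Morrey's inequality, $|b|\lesssim1$ on $B_{2+\eta}$. Set
\begin{equation}\label{e:par}
h_0=\eps^\delta,\quad L=h_0^8,\quad h_1=h_0^{50},\quad\ell=h_0^{200},\quad P=\eps^{5/4},\quad d=\eps^{3/4+\sigma},\quad V=P/d^2 .
\end{equation}
Fix a radial $\psi\in C_c^\infty(B_1)$ with $\int\psi=1$ and $\int|x|^2\psi=0$, and put $\psi_h=h^{-2}\psi(\cdot/h)$. Convolution with $\psi_h$ preserves integrals against $\cP$.

A component is \emph{passive} unless it belongs to a running copy of $\A_k$ or to the dipole of Section \ref{s:wake}. Let $\tp$ be the sum of the passive components. Until the last step of Section \ref{s:close}, we maintain the standing bounds
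\begin{equation}\label{e:stand}
\begin{gathered}
t\le\eps^\sigma,\qquad\text{all components are supported in }B_{3/2},\\
\|\tp\|_\infty\le C_*,\qquad\|\tp\|_1\le\eps^{1-30\delta},\qquad\|v\|_q\le\eps^{1-\sigma/2},
\end{gathered}
\end{equation}
where $C_*$ depends only on $\psi$.

One continuity argument handles \eqref{e:stand}, the hypothesis (H2) for each copy of $\A_k$, and the bounds called provisional below. We assume them before some time, use (C1)--(C5) for the copies up to and including that time, and recover them with room to spare. This is legitimate for three reasons. There are finitely many operations. The state just after an operation is estimated using earlier times only. Between operations everything varies continuously, except possibly $b$, whose bound is assumed.

By \eqref{e:stand} and \eqref{b:basic}, the slow velocity $U=b+K\tp$ satisfies
\begin{equation}\label{e:U}
\|U\|_{L^\infty(B_2)}+\|\nabla U\|_{L^p(B_2)}\lesssim1,\qquad|U(x)-U(x')|\lesssim|x-x'|^{1-2/p}\ \text{ on }B_2 .
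\end{equation}
Also $\|K\tp\|_{\dot H^\beta}\lesssim\eps^{1/2}$, and $\|K\tp\|_q\lesssim\eps^{1-30\delta}$ whenever $\tp$ has mean zero.

Let $g$ be a component with $\|g\|_1\le\eps^{1-\sigma/2}$ and $\|g\|_\infty\lesssim1$. Then $\int|g||u|\lesssim\eps^{1-\sigma/2}$ and $\|u\|_{L^1(B_2)}\lesssim1$. So Lemma \ref{l:transport} gives
\begin{equation}\label{e:tr}
\Big|\int\varphi\,(g(t)-g(s))\Big|\lesssim\eps^{1+\sigma/2}\|\nabla\varphi\|_{L^\infty(B_2)},\qquad
\|g(t)-g(s)\|_1\lesssim\eps^\sigma\|\nabla g(s)\|_\infty .
\end{equation}
The first bound also holds for $|g|$.

Call a stage of the construction \emph{cheap} if:
\begin{itemize}
\item its duration is $\ll\eps^\sigma$, and its kicks have total size $\ll2^{-k}\eps$;
\item throughout it, $\|v\|_q\ll\eps^{1-\sigma/2}$ and $\|v\|_{\dot H^\beta}\ll\eps^\sigma$;
\item trajectories in $B_2$ move by $\lesssim h_0$, and new components are created in $B_{1+O(h_0)}$.
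\end{itemize}

\begin{lem}[Confinement]\label{l:conf}
Let $h\ge h_1$. Suppose that for a time at most $\eps^\sigma$ we have $|u|\lesssim1$ on $B_2$ outside a fixed family of balls, of radii $\lesssim h$ and mutual distances at least $h$. Then a trajectory moves by $\lesssim h$ as long as it remains in $B_2$.
\end{lem}
\begin{proof}
Outside the balls it travels a total length $\lesssim\eps^\sigma\ll h$. So it meets at most one of them.
\end{proof}

\subsection{Mollification}

We use the word \emph{waste} for passive components that are set aside until Section \ref{s:close}.

\begin{prop}\label{p:moll}
Let $h\in\{h_0,h_1\}$. Let $f$ be a component supported in $B_{1+O(h_0)}$, with $\|f\|_1\le\eps h^{-1/2}$ and $\|f\|_\infty\le1$. There is a cheap stage that replaces $f$ by the component $\psi_h*f$, created at its start, and by waste of $L^1$ norm at most $\eps^{1+\sigma/4}$. Throughout the stage, the passive descendants of $f$ have total supremum at most $C(\psi)$ and total $L^1$ norm $\lesssim\|f\|_1+\eps$.
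\end{prop}
\begin{proof}
\emph{Construction.} Let $Q$ range over the squares of side $h$ in a grid that meet $\supp f$, with centres $x_Q$. Regroup
\[
f=\psi_h*f+\sum_Qf_Q,\qquad f_Q=1_Qf-\psi_h*(1_Qf).
\]
Each $f_Q$ is balanced and supported in $B_{2h}(x_Q)$. Let $M_Q$ be the least positive integer with $\|f_Q\|_1\le\eps h^2M_Q^2$, and put $\tau_Q=h^{3/p}/M_Q$. Then
\begin{equation}\label{e:MQ}
\sum_QM_Q\le\sum_QM_Q^2\lesssim h^{-2}+\frac{\|f\|_1}{\eps h^2}\lesssim h^{-5/2}.
\end{equation}
Split $f_Q$ into $M_Q$ equal pieces. Colour the squares with $400$ colours, so that centres of the same colour are at least $20h$ apart. We treat the colours one after another, the squares of one colour in parallel, and the pieces of one square one after another.

To treat a piece, let $g$ be the restriction of its current value to $B_{3h}(x_Q)$. Run $\A_k(\eps)$ on this ball with time unit $\tau_Q$, handing it $g-\Pi g$. Send $\Pi g$, the part of the piece outside the ball, and finally the residue to the waste. The stage lasts at most $400h^{3/p}\eps^\sigma\ll\eps^\sigma$.

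\emph{The hypotheses.} We have $\|g-\Pi g\|_1\lesssim\eps h^2M_Q\ll\eps h^2/\tau_Q$ and $\|g-\Pi g\|_\infty\lesssim1\ll1/\tau_Q$. This is (H1). Let $v_Q$ and $\xi_Q$ be the velocity and centre of the copy running at $Q$. Provisionally $|\xi_Q-x_Q|\le h/2$, so that the vorticity of this copy lies in $B_{4h}(x_Q)$. By (C2) and \eqref{e:MQ},
\begin{equation}\label{e:sumq}
\sum_Q\|v_Q\|_q\lesssim\eps^{1-\sigma/2}h^{3-5/p}\sum_QM_Q\ll\eps^{1-\sigma/2}.
\end{equation}
The external field of this copy is $U+\sum_{Q'\ne Q}v_{Q'}$. By \eqref{e:U}, \eqref{e:sumq} and \eqref{b:far}, its $W^{1,p}$ and $L^\infty$ norms on $B_{7h}(x_Q)$ are $\lesssim1$. Since $1\ll h^{2/p}/\tau_Q$, we recover (H2). We also recover $|\xi_Q-x_Q|\lesssim\eps^\sigma\ll h$.

\emph{The stage is cheap.} The bound on $\|v\|_q$ follows from \eqref{e:sumq}. By (C3), \eqref{e:MQ} and \eqref{b:cross},
\[
\Big\|\sum_Qv_Q\Big\|_{\dot H^\beta}^2\lesssim\eps^{2\sigma}h^{4-2\beta-6/p}\,h^{-5/2}+h^{-4}\Big(\sum_Q\|v_Q\|_q\Big)^2\ll\eps^{2\sigma},
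\]
because $\frac32-2\beta>\frac16$. By (C4), the kicks have total size
\[
\lesssim2^{-k}\eps\sum_QM_Qh^4/\tau_Q\lesssim2^{-k}\eps h^{3/2-3/p}\ll2^{-k}\eps .
\]
While one colour is treated, $|u|\lesssim1$ on $B_2$ outside the balls $B_{5h}(x_Q)$ of that colour. So Lemma \ref{l:conf} bounds displacements by $O(h)$.

\emph{The waste.} Apply \eqref{e:tr} to $|f_Q|$, with $\varphi=h^{-1}\operatorname{dist}(\cdot,B_{2h}(x_Q))$. The part of $f_Q(t)$ outside $B_{3h}(x_Q)$ has $L^1$ norm $\lesssim h^{-1}\eps^{1+\sigma/2}$. The rescaled polynomials that define $\Pi$ have $C^1(B_2)$ norm $\lesssim h^{-2}$, and $f_Q$ was initially balanced. So \eqref{e:tr} also gives $\|\Pi g\|_1\lesssim h^{-3}\eps^{1+\sigma/2}/M_Q$. Each residue has $L^1$ norm $\lesssim\eps^{1+\sigma/2}h^2/\tau_Q$. The sum of all these terms is $\lesssim h^{-5}\eps^{1+\sigma/2}\ll\eps^{1+\sigma/4}$.

The suprema of all the residues and all the $\Pi g$ add up to $\ll1$. Along any trajectory only boundedly many $f_Q$ are non-zero, and each contributes at most $\|f_Q\|_\infty$ through its waiting and discarded parts. This gives the last assertion.
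\end{proof}

\section{Definition of the dipoles and their paths}\label{s:dipole}

\subsection{Chaplygin dipoles}

Let $\lambda$ be the first positive zero of the Bessel function $J_1$. For $|y|\le1$ put
\[
\Omega(y)=-\frac{2\lambda J_1(\lambda|y|)}{J_0(\lambda)}\frac{y_2}{|y|},\qquad Z(y)=2-\frac{2J_0(\lambda|y|)}{J_0(\lambda)},
\]
and extend both by zero to Lipschitz functions. For $X\in\mathbb C$, $I=|I|e^{i\vartheta}$, $g\in\R$ and $\rho>0$, define
\[
D[X,I,g,\rho](x)=\frac{|I|}{\rho^3}\,\Omega\Big(e^{-i\vartheta}\frac{x-X}\rho\Big)+\frac g{\rho^2}\,Z\Big(\frac{x-X}\rho\Big).
\]
We call $\vartheta$ the \emph{heading}.

\begin{lem}\label{l:dip}
There is a constant $c_Z$ such that
\begin{equation}\label{e:mom}
\int D=2\pi g,\qquad\int(x-X)D=2\pi iI,\qquad\int|x-X|^2D=2\pi c_Zg\rho^2 .
\end{equation}
For $|x-X|\ge\rho$ we have $|KD(x)|\le|I||x-X|^{-2}+|g||x-X|^{-1}$. If $g,\rho$ are constant and
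\[
\dot X=I/\rho^2+U_0(t),\qquad\dot I=igI/\rho^2,
\]
then $\partial_tD+(KD+U_0(t))\cdot\nabla D=0$.
\end{lem}
\begin{proof}
Let $\Psi=-\lambda^{-2}\Omega$ for $|y|\le1$, and $\Psi=y_2(1-|y|^{-2})$ for $|y|\ge1$. Since $J_1'(\lambda)=J_0(\lambda)$, the function $\Psi$ is $C^1$, and $\Delta\Psi=\Omega$. So $\Psi-y_2$ is the stream function of $\Omega$. Its far field shows that $\int y\,\Omega=2\pi i$.

In the disc, the radial function $Z$ has stream function
\[
\zeta=\frac{|y|^2}2+\frac{2J_0(\lambda|y|)}{\lambda^2J_0(\lambda)} .
\]
As $J_0'(\lambda)=0$, we get $\int Z=2\pi$. These facts and parity give \eqref{e:mom} and the bound on $KD$.

For the last claim we may take $\rho=1$ and $U_0=0$. The profile moves rigidly, with speed $|I|$ in the direction of the heading and with angular velocity $g$. The stream function of $KD$ relative to this rigid motion is $\Psi_*=|I|\Psi+g(\zeta-|y|^2/2)$. In the disc $D=2g-\lambda^2\Psi_*$, so $\nabla^\perp\Psi_*\cdot\nabla D=0$. Outside the disc $D=0$. Since $D$ is Lipschitz, there is no boundary term.
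\end{proof}

\subsection{Closed curves}

For $\alpha\in\{0,\frac\pi4,\frac\pi2,\frac{3\pi}4\}$ let
\[
\cC_\alpha(\vartheta)=L\Big(-ie^{i\vartheta}-\frac i{12}e^{3i\vartheta-2i\alpha}+\frac i4e^{-i\vartheta+2i\alpha}\Big),\qquad
\frac1{\kappa_\alpha(\vartheta)}=L\Big(1+\frac12\cos2(\vartheta-\alpha)\Big).
\]
Then $\cC_\alpha'=e^{i\vartheta}/\kappa_\alpha$. So $\cC_\alpha$ is a closed convex curve with curvature $\kappa_\alpha$, parametrised by its tangent angle. For $y\in\R^2$ define a measure of total variation $\lesssim1/L$ by
\begin{equation}\label{e:w}
\langle\w_{\alpha,y},\varphi\rangle=-2\pi\int_0^{2\pi}\varphi(y+\cC_\alpha)\,\kappa_\alpha'\,d\vartheta
=2\pi\int_0^{2\pi}\nabla\varphi(y+\cC_\alpha)\cdot e^{i\vartheta}\,d\vartheta .
\end{equation}
Let $R_\alpha$ be the matrix of the reflection $z\mapsto ie^{2i\alpha}\bar z$. When $\nabla\varphi$ is expanded about $y$, the constant term integrates to zero. In the linear term, only the last summand of $\cC_\alpha$ contributes. Hence
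\begin{equation}\label{e:taylor}
\langle\w_{\alpha,y},\varphi\rangle=\tfrac{\pi^2}2L\,R_\alpha:\nabla^2\varphi(y)+O\big(L^2\|\nabla^3\varphi\|_\infty\big).
\end{equation}

\begin{lem}\label{l:curves}
Let $f=\psi_{h_0}*\theta_0$. There is a family of $O(\eps^{-400\delta})$ triples $(\alpha,y,N)$, with $y\in B_{1+4h_0}$ and $N$ a positive integer, such that
\[
\sum N\lesssim\eps^{-1/4-12\delta},\qquad\|\psi_{h_1}*W+f\|_\infty\lesssim\eps h_0,\qquad\text{where }W=P\sum N\w_{\alpha,y}.
\]
\end{lem}
\begin{proof}
The function $f$ is balanced and $\|f\|_{H^3}\lesssim\eps h_0^{-4}$. By Lemma \ref{l:divdiv}, $f=\dv\dv S$ with $S$ symmetric, trace-free, supported in $B_{1+2h_0}$, and $\|S\|_{C^3}\lesssim\eps h_0^{-4}$. Take a cutoff $\chi\ge0$ that equals $1$ on this ball, is supported in $B_{1+3h_0}$, and has $\|\chi\|_{C^3}\lesssim h_0^{-3}$. Put
\[
a_\alpha=\frac2{\pi^2L}\Big(\|S\|_\infty\chi-\frac14S:R_\alpha\Big)\ge0 .
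\]
Since $\sum R_\alpha=0$ and $\sum(S:R_\alpha)R_\alpha=4S$, we have $\frac{\pi^2}2L\sum a_\alpha R_\alpha=-S$. Apply \eqref{e:taylor} to $a_\alpha(x-\cdot)$. It shows that the function $W_0=\sum_\alpha\int a_\alpha(y)\w_{\alpha,y}\,dy$ satisfies
\[
\|W_0+f\|_\infty\lesssim L\eps h_0^{-7}=\eps h_0 .
\]

For each square of side $\ell$ in a grid, with centre $y$, let $N$ be the integer part of $P^{-1}\int a_\alpha$ over that square. Discard the triples with $N=0$. As $\|a_\alpha\|_1\lesssim\eps h_0^{-12}$, the bound on $\sum N$ follows. The two expressions in \eqref{e:w} control the errors from moving and from rounding the weights:
\[
|\langle W-W_0,\varphi\rangle|\lesssim\big(\ell\eps h_0^{-20}+P\ell^{-2}\big)\|\nabla\varphi\|_\infty .
\]
Take $\varphi=\psi_{h_1}(x-\cdot)$, whose gradient is $\lesssim h_0^{-150}$. Since also $\|\psi_{h_1}*f-f\|_\infty\lesssim h_1\eps h_0^{-3}$, the lemma follows.
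\end{proof}

\section{The wake}\label{s:wake}

We now produce an approximation of $W$, using one dipole at a time. For $d\le\rho\le\eps^{1/8}$ define the time step
\[
\tau(\rho)=c_0\frac{d^3}P\Big(\frac\rho d\Big)^{3/2},
\]
where $c_0$ is a small constant fixed below. By \eqref{e:par} and $\beta>1/2$, with $\tau=\tau(\rho)$,
\begin{equation}\label{e:tau}
\frac{P\tau}{\rho^3}\le c_0,\qquad\tau\le\eps^{1/16},\qquad\frac P\rho\,\tau=c_0^2\eps^{1+3\sigma}\frac{\rho^2}\tau,\qquad
\frac{\rho^{2-\beta}}\tau\lesssim\frac P{d^{1+\beta}}\le\eps^{23\sigma}.
\end{equation}
The last inequality is where the restriction $\beta<2/3$ is essential. Note also that $\rho^{-2/p}\le\eps^{-2\delta}$.

\subsection{One step}

A \emph{dipole state} at time $t_j$ consists of a component $\Theta_j$ and parameters with
\begin{equation}\label{e:state}
|X_j|\le\tfrac54,\qquad\tfrac P2\le|I_j|\le2P,\qquad\tfrac P{2L}\le g_j\le\tfrac{2P}L,\qquad d\le\rho_j\le\eps^{1/8}.
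\end{equation}
We require that $e_j=\Theta_j-D[X_j,I_j,g_j,\rho_j]$ be balanced, and that it satisfy (H1) on $B_{20\rho_j}(X_j)$ with time unit $\tau(\rho_j)$.

Write $\rho=\rho_j$ and $\tau=\tau(\rho_j)$. The step consists of handing $e_j$ to $\A_k(\eps)$ and waiting until $t_{j+1}=t_j+\tau$. Let $\tc$ be the vorticity of this copy, or its transported residue once it has stopped. Let $\td$ be the component that starts from $D[X_j,I_j,g_j,\rho]$. Put $\Theta=\td+\tc$, so that $u=U+K\Theta$. We compare $\Theta$ with
\[
D(t)=D[X(t),I(t),g_j,\rho],\qquad\dot X=I/\rho^2+U(t,X),\qquad\dot I=ig_jI/\rho^2,
\]
starting from $(X_j,I_j)$. Denote the values at $t_{j+1}$ by $\tilde X_j$ and $\tilde I_j=|I_j|e^{i\tilde\vartheta_j}$.

\begin{lem}\label{l:step}
If $c_0$ is small, then \textup{(H2)} holds for this copy, and the following hold.
\begin{enumerate}
\item[\textup{(a)}] Throughout the step, $\supp\td\subset B_{2\rho}(X)$ and $\supp\tc\subset B_{30\rho}(X)$. The field $K\tc$ displaces any trajectory by $\ll\rho$. At the end, $\supp\Theta\subset B_{6\rho}(\tilde X_j)$.
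\item[\textup{(b)}] Throughout the step, $\|\td-D\|_1\lesssim\frac P\rho(\eps^{1+\sigma/2}+\tau\eps^{-2\delta})$.
\item[\textup{(c)}] At the end, $\int\Theta=\int D$, and $|\int(\Theta-D)\varphi|\lesssim P\tau\eps^{-2\delta}$ for $\varphi=x-\tilde X_j$ and for $\varphi=|x-\tilde X_j|^2/\rho$.
\item[\textup{(d)}] Throughout the step, $\|K\tc\|_q\ll P$, $\|v\|_q\ll\eps^{1-\sigma/2}$ and $\|v\|_{\dot H^\beta}\ll\eps^\sigma$. The kicks have total size $\lesssim2^{-k}P\tau$.
\end{enumerate}
\end{lem}
\begin{proof}
Provisionally $\supp\td\subset B_{2\rho}(X)$, and the centre of the copy is within $\rho$ of $X$. By \eqref{b:basic},
\[
\|\td\|_\infty+\rho^{-1}\|K\td\|_\infty+\rho^{-2/p}\|\nabla K\td\|_p\le C_1P/\rho^3,
\]
with $C_1$ independent of $c_0$. The external field of the copy is $U+K\td$. So (H2) follows from \eqref{e:U} and \eqref{e:tau} if $C_1c_0$ is small. By (C2), (C5) and \eqref{b:dual},
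\begin{equation}\label{e:child}
\|K\tc\|_q\lesssim\eps^{1-\sigma/2}\frac{\rho^{3-2/p}}\tau\lesssim P\tau\eps^{-4\sigma}\ll P,\qquad
\int_{t_j}^{t_{j+1}}\|K\tc\|_{L^1(B_\rho(X))}\,dt\lesssim\eps^{1+\sigma/2}\rho^3 .
\end{equation}
For the second bound we used that the copy runs for a time at most $\eps^\sigma\tau$.

(a) By (C1) and (C5), $K\tc$ displaces any trajectory by $\ll\rho$. Within $50\rho$ of $X$, the remaining velocity relative to $\dot X$ is at most $(C_1+2)P/\rho^2+O(\rho^{1-2/p})$. For small $c_0$, trajectories in this region therefore move by at most $\rho/10$ relative to $X$. The same holds for the centre of the copy. This recovers the provisional bounds, and (C1) and (C5) give the supports.

(b) We have $\|\nabla D\|_\infty\lesssim P/\rho^4$. Lemma \ref{l:dip}, \eqref{b:strong} and \eqref{b:basic} give
\begin{align*}
\frac d{dt}\|\td-D\|_1&\le\big\|\big(K(\td-D)+K\tc+U-U(X)\big)\cdot\nabla D\big\|_1\\
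&\lesssim\frac P{\rho^4}\Big(\rho\|\td-D\|_1+\|K\tc\|_{L^1(B_\rho(X))}+\rho^{3-2/p}\Big).
\end{align*}
Now use Gr\"onwall's inequality, \eqref{e:tau} and \eqref{e:child}.

(c) Let $Y(t)=\int_t^{t_{j+1}}U(t',X(t'))\,dt'$. For $\varphi\in\cP$ put $\varphi_t=\varphi(\cdot+Y(t))$. By \eqref{b:anti}, $\int D\varphi_t$ is constant. Since kicks are balanced, \eqref{b:anti} also gives
\[
\frac d{dt}\int\Theta\varphi_t=\int\Theta\,F,\qquad F=(U-U(X))\cdot\nabla\varphi_t .
\]
The two integrals agree at $t_j$, because $e_j$ is balanced. For the stated $\varphi$ we have $|\nabla\varphi_t|+\rho|\nabla^2\varphi_t|\lesssim1$ on $B_{30\rho}(X)$. On this ball, therefore, $|F|\lesssim\rho^{1-2/p}$ and $\|\nabla F\|_p\lesssim1$. Hence $|\int\td F|\lesssim P\rho^{-2/p}$. By \eqref{b:dual} and \eqref{e:child}, $|\int\tc F|\lesssim P$. Integrating in time proves (c).

(d) Let $\theta^Z$ be the second summand in the definition of $D(t)$. Both $\td-\theta^Z$ and $\tp+\theta^Z$ have mean zero. By \eqref{b:dual}, their velocities have $L^q$ norms $\lesssim P\rho^{-2/p}$ and $\lesssim\eps^{1-30\delta}$ respectively. With \eqref{e:child}, this bounds $\|v\|_q$. Next, \eqref{b:basic}, (C3), (C5) and \eqref{e:tau} give
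\[
\|K\td\|_{\dot H^\beta}\lesssim P\rho^{-1-\beta}\le\eps^{23\sigma},\qquad\|K\tc\|_{\dot H^\beta}\lesssim\eps^\sigma\rho^{2-\beta}/\tau\ll\eps^\sigma .
\]
Finally, the kicks have total size $\lesssim2^{-k}\eps\rho^4/\tau\lesssim2^{-k}P\tau\rho\eps^{-3\sigma}\le2^{-k}P\tau$.
\end{proof}

At the end of the step we may change the circulation and the radius slightly. Let $g_{j+1},\rho_{j+1}$ lie in the ranges \eqref{e:state}, with
\begin{equation}\label{e:change}
|g_{j+1}-g_j|\le P\tau/\rho,\qquad|\rho_{j+1}-\rho|\le\eps^{-2\sigma}\tau\rho .
\end{equation}
Let $w_j$ be the multiple of the indicator function of $B_\rho(\tilde X_j-10\rho e^{i\tilde\vartheta_j})$ with integral $2\pi(g_j-g_{j+1})$. We \emph{shed} it: we regroup $\Theta=\Theta_{j+1}+w_j$ and make $w_j$ passive.

\begin{lem}\label{l:refit}
There are $X_{j+1},I_{j+1}$ with
\begin{equation}\label{e:refit}
\rho^{-1}|X_{j+1}-\tilde X_j|+P^{-1}|I_{j+1}-\tilde I_j|\lesssim\tau\eps^{-2\delta},
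\end{equation}
such that $e_{j+1}$ is balanced and satisfies \textup{(H1)} on $B_{20\rho_{j+1}}(X_{j+1})$ with time unit $\tau(\rho_{j+1})$.
\end{lem}
\begin{proof}
Put the origin at $\tilde X_j$ and write $g=g_{j+1}$. Then $\int\Theta_{j+1}=2\pi g$. Define $\hat I$ and $A$ by
\[
\int x\,\Theta_{j+1}=2\pi i\hat I,\qquad\int|x|^2\Theta_{j+1}=2\pi(c_Zg\rho_{j+1}^2+A).
\]
Use Lemma \ref{l:step}(c), \eqref{e:mom}, \eqref{e:change} and $\rho\eps^{-2\sigma}\ll L$. They give $|\hat I-\tilde I_j|+|A|/\rho\lesssim P\tau\eps^{-2\delta}$.

Since $g|A|\ll|\hat I|^2$, the equation $2s|\hat I|-gs^2=A$ has a real root with $|s|\lesssim\rho\tau\eps^{-2\delta}$. Take
\[
X_{j+1}=is\hat I/|\hat I|,\qquad I_{j+1}=\hat I-gs\hat I/|\hat I| .
\]
By \eqref{e:mom}, $e_{j+1}$ is then balanced, and \eqref{e:refit} holds.

The new dipole differs from $D(t_{j+1})$ by $\lesssim\frac P\rho\tau\eps^{-2\sigma}$ in $L^1$, and $\|w_j\|_1$ obeys the same bound. With Lemma \ref{l:step}(b), (C5) and \eqref{e:tau},
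\[
\|e_{j+1}\|_1\lesssim\eps^{1+\sigma/2}\frac{\rho^2}\tau+\frac P\rho\tau\eps^{-2\sigma}\ll\eps\frac{\rho^2}\tau .
\]
Also $\|e_{j+1}\|_\infty\le3C_1P/\rho^3+O(1+\eps/\tau)\le1/(2\tau)$ for small $c_0$, and $\supp e_{j+1}\subset B_{12\rho}$. Since $|\rho_{j+1}/\rho-1|\ll1$, (H1) follows.
\end{proof}

\subsection{One run}

Fix a triple $(\alpha,y,N)$ from Lemma \ref{l:curves}. Start with
\[
X_0=y+\cC_\alpha(0),\qquad I_0=P,\qquad g_0=P\kappa_\alpha(0),\qquad\rho_0=\eps^{1/8}.
\]
Create the component $\Theta_0=D[X_0,I_0,g_0,\rho_0]$ together with $-\Theta_0$, and send the latter to the waste. We lift the headings $\vartheta_j,\tilde\vartheta_j$ continuously to $\R$, starting from $\vartheta_0=0$. The run has three parts, in which $\tau_j=\tau(\rho_j)$.
\begin{enumerate}
\item[(i)] Keep $g_j=g_0$ and set $\rho_{j+1}=\max\{d,(1-\eps^{-2\sigma}\tau_j)\rho_j\}$, until the radius is $d$. Let $2\pi m$ be the first multiple of $2\pi$ that exceeds the current heading by more than $1$. Define $\kappa=\kappa_\alpha$ on $[2\pi m,2\pi(m+N)]$, and $\kappa=\kappa_\alpha(0)$ elsewhere.
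\item[(ii)] Keep $\rho_j=d$ and set $g_{j+1}=P\kappa(\tilde\vartheta_j)$, until the heading exceeds $2\pi(m+N)+1$.
\item[(iii)] Keep $g_j=g_0$ and set $\rho_{j+1}=\min\{\rho_0,(1+\eps^{-2\sigma}\tau_j)\rho_j\}$. After one complete step with radius $\rho_0$, send $\Theta$ to the waste.
\end{enumerate}
Shedding occurs only in part (ii). The first two bounds in \eqref{e:state} are provisional.

\begin{prop}\label{p:run}
The run lasts for a time $\lesssim\eps^{2\sigma-4\delta}$. During it, $\Theta$ is supported in a ball of radius $O(L)$ about $y$, and $|u|\lesssim1$ on $B_2$ outside that ball. The waste has $L^1$ norm $\lesssim\eps^{9/8}$ and supremum $\lesssim\eps^{7/8}$. The shed pieces, taken at their times of creation, satisfy
\begin{equation}\label{e:shed}
\sum_j\|w_j\|_1\lesssim\frac{PN}L,\qquad
\Big|\sum_j\int w_j\varphi-PN\langle\w_{\alpha,y},\varphi\rangle\Big|\lesssim\eps^\sigma\frac{PN}L\|\nabla\varphi\|_\infty .
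\end{equation}
At all times, the sum of the transported pieces has supremum $\lesssim PN/(dL^2)$.
\end{prop}
\begin{proof}
\emph{Duration.} Parts (i) and (iii) last $\lesssim\eps^{2\sigma}\log(1/\eps)$. In part (ii) we have $V\tau=c_0d$. By \eqref{e:refit}, each step there increases the heading by
\[
g_j\tau/d^2+O(\tau\eps^{-2\delta})\sim V\tau/L\sim d/L .
\]
So part (ii) lasts $\lesssim NL/V\lesssim\eps^{2\sigma-4\delta}$. Moreover
\begin{equation}\label{e:dg}
|g_{j+1}-g_j|\lesssim Pd/L^2\ll c_0d^2=P\tau/d,
\end{equation}
as required in \eqref{e:change}. Summed over the run, the errors $\tau_j\eps^{-2\delta}$ in \eqref{e:refit} are $\ll\eps^\sigma$. In particular, $|I_j|=P(1+O(\eps^\sigma))$.

\emph{The path.} Let $\cC(\vartheta)=\cC_\alpha(0)+\int_0^\vartheta e^{i\vartheta'}\kappa(\vartheta')^{-1}d\vartheta'$. Then $|\cC|\lesssim L$, and $\cC=\cC_\alpha$ on $[2\pi m,2\pi(m+N)]$. In one step,
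\[
\tilde X_j-X_j=\frac{|I_j|}{g_j}\int_{\vartheta_j}^{\tilde\vartheta_j}e^{i\vartheta}\,d\vartheta+O(\tau_j).
\]
For $\vartheta$ in this range, $P/g_j-1/\kappa(\vartheta)$ vanishes in parts (i) and (iii), and is $O(d)$ in part (ii). The heading increases by $\lesssim N$ in part (ii), and $dN\lesssim\eps^{1/2}$. Summing the increments of $X_j-\frac{|I_j|}P\cC(\vartheta_j)$, we find
\begin{equation}\label{e:path}
X_j=y+\cC(\vartheta_j)+O(\eps^\sigma).
\end{equation}
This recovers \eqref{e:state} and locates $\Theta$. At distance at least $L$ from its support, $|K\td|\lesssim P/(dL)\ll1$, and $|K\tc|\lesssim P/L^2\ll1$ by \eqref{b:far}. The bounds on the waste follow from $P/\rho_0=\eps^{9/8}$, $P/\rho_0^3=\eps^{7/8}$ and (C5).

\emph{The shed pieces.} In part (ii), $w_j$ has integral $-2\pi P\int_{\tilde\vartheta_{j-1}}^{\tilde\vartheta_j}\kappa'\,d\vartheta$. By \eqref{e:path}, its support lies within $O(\eps^\sigma)$ of $y+\cC(\vartheta)$ for every $\vartheta$ in that interval. Comparing with \eqref{e:w} gives \eqref{e:shed}.

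\emph{The supremum.} By \eqref{e:dg}, $\|w_j\|_\infty\lesssim P/(dL^2)$. So it suffices to show that a trajectory $x(t)$ receives only $O(1)$ pieces while the heading increases by $1/10$.

Suppose $x(t_{j+1})\in\supp w_j$. Put $z(t)=(X(t)-x(t))\cdot e^{i\tilde\vartheta_j}$, where $X(t)$ is the reference position in the current step. Just before the refitting at $t_{j+1}$ we have $z\ge9d$. Suppose that the heading is within $1/5$ of $\tilde\vartheta_j$ and, provisionally, that $z\ge8d$. Then $\dot X\cdot e^{i\tilde\vartheta_j}\ge\frac9{10}V$, since $|U|\lesssim1\ll V$. By Lemma \ref{l:dip} and Lemma \ref{l:step}(a),(b),
\[
|K\td(x)|\le|KD(x)|+|K(\td-D)(x)|\le V/10 .
\]
In each step, $K\tc$ and the jump \eqref{e:refit} change $z$ by $\ll d$, whereas $V\tau=c_0d$. Hence
\[
z(t)\ge\tfrac{17}2d+\tfrac V2(t-t_{j+1}),
\]
which recovers the provisional bound. A trajectory can receive a piece only when $z\le11d$. This happens for at most $O(1/c_0)$ further steps.
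\end{proof}

\subsection{All the runs}

\begin{cor}\label{c:wake}
Let $f=\psi_{h_0}*\theta_0$. There is a cheap stage that produces waste of $L^1$ norm at most $\eps^{1+\sigma/4}$ and supremum $\ll1$, together with a passive component $w$. Throughout the stage $\|w\|_1\lesssim\eps h_0^{-20}$ and $\|w\|_\infty\ll1$. At its end,
\[
\|\psi_{h_1}*w+f\|_\infty\lesssim\eps h_0 .
\]
\end{cor}
\begin{proof}
Tile the plane by squares of side $L$. Colour them with boundedly many colours, so that the balls of Proposition \ref{p:run} belonging to different squares of one colour are at least $L$ apart. Perform the runs of Lemma \ref{l:curves} one after another, ordered by the colour of the square containing $y$. Let $w$ be the sum of all the pieces shed so far.

The total duration is $\lesssim\eps^{2\sigma-404\delta}\ll\eps^\sigma$. Lemma \ref{l:conf}, applied once for each colour, bounds displacements by $O(L)$. With Lemma \ref{l:step}(d), this shows that the stage is cheap. The bounds on the waste follow by summing over the $O(\eps^{-400\delta})$ runs.

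Since $\sum PN/L\lesssim\eps h_0^{-20}$, Proposition \ref{p:run} gives the bound on $\|w\|_1$. It also gives $\|w\|_\infty\lesssim\eps h_0^{-20}/(dL)\ll1$. Between sheddings, $w$ is transported and $\int|w||u|\lesssim\eps^{1-\sigma/2}$. So \eqref{b:weak} and \eqref{e:shed} give
\[
|\langle w-W,\varphi\rangle|\lesssim\eps^{1+\sigma/2}\|\nabla\varphi\|_\infty .
\]
Take $\varphi=\psi_{h_1}(x-\cdot)$, and use Lemma \ref{l:curves} and $\eps^{\sigma/2}h_1^{-3}\ll h_0$.
\end{proof}

\section{The new error and the end of the iteration}\label{s:close}

The protocol $\A_{k+1}(\eps)$ begins with three cheap stages.
\begin{enumerate}
\item Apply Proposition \ref{p:moll} to $\theta_0$ with $h=h_0$. This creates $f=\psi_{h_0}*\theta_0$.
\item Apply Corollary \ref{c:wake}. This creates $w$.
\item Apply Proposition \ref{p:moll} to $w$ with $h=h_1$, which is allowed because $h_0^{-20}\ll h_1^{-1/2}$. This creates $f'=\psi_{h_1}*w$.
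\end{enumerate}
The conclusions of these results recover the standing bounds \eqref{e:stand}. The three stages end at a time $t_*\ll\eps^\sigma$, and until then $\supp\theta\subset B_{1+O(h_0)}$.

A trajectory that meets $B_{7/4}$ moves by $O(h_0)$. Since $|b|\lesssim1$ on $B_2$, it satisfies $|\int_0^tv|\lesssim h_0$ for $t\le t_*$. Along every other trajectory $|v|\lesssim\|v\|_q$ by \eqref{b:far}, so the same bound holds.

\begin{prop}\label{p:new}
At time $t_*$ there is $r=1+O(h_0)$, $r\ge1$, such that $\supp\theta\subset B_r$ and
\[
\|\theta\|_1\lesssim\eps h_0,\qquad\|\theta\|_\infty\lesssim1,\qquad\|\Pi\theta\|_\infty\ll\eps^{1+\sigma/2}.
\]
\end{prop}
\begin{proof}
At this time $\theta$ consists of the waste and of the transported $f$ and $f'$. When they were created, $\|f+f'\|_\infty\lesssim\eps h_0$, and both had gradient $\lesssim\eps h_0^{-170}$. By \eqref{e:tr}, transport changes each of them by $\lesssim\eps^{1+\sigma}h_0^{-170}\ll\eps h_0$ in $L^1$. The waste has $L^1$ norm $\lesssim\eps^{1+\sigma/4}\ll\eps h_0$. This proves the first bound. The second is part of \eqref{e:stand}.

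For $\varphi\in\{1,x_1,x_2,|x|^2\}$, \eqref{b:anti} and \eqref{b:dual} give
\[
\Big|\frac d{dt}\int\theta\varphi\Big|=\Big|\int\theta\,b\cdot\nabla\varphi\Big|\lesssim\|v\|_q\le\eps^{1-\sigma/2}.
\]
Kicks do not change these integrals. They vanish initially, and $t_*\ll\eps^\sigma$. The third bound follows.
\end{proof}

To finish, put $\eps'=\eps^{1+\delta/2}$ and $\eta'=(\eps')^{\delta/2}\ll\eta$. Run $\A_k(\eps')$ on $B_r$ with a small constant time unit $c_1$, handing it $\theta-\Pi\theta$. Keep $\Pi\theta$ passive. The protocol $\A_{k+1}(\eps)$ stops when this copy stops.

Hypothesis (H1) holds by Proposition \ref{p:new}, since $\eps h_0\ll\eps'$. The external field of the copy is $b$ plus the velocity of the transported $\Pi\theta$. Its centre $\xi'$ therefore moves by $\lesssim\eps^\sigma$. As $h_0\ll\eta$, we have $B_{(2+\eta')r}(\xi')\subset B_{2+\eta}$. So (H2) holds if $c_1\le1/2$.

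We now check the conclusions for $\A_{k+1}(\eps)$. Up to time $t_*$, (C1)--(C3) hold with room to spare, because the stages are cheap. After that, the copy contributes
\[
\lesssim\eta'\ll\eta,\qquad\lesssim(\eps')^{1-\sigma/2}\ll\eps^{1-\sigma/2},\qquad\lesssim(\eps')^\sigma\ll\eps^\sigma
\]
to the three bounds respectively. The mean-free component $\Pi\theta$ contributes $\ll\eps$ to each. This proves (C1)--(C3).

The kicks of the three stages have total size $\ll2^{-k}\eps$, and those of the last copy have total size $\lesssim2^{-k}\eps'\ll2^{-k}\eps$. For small $\eps_0$ the sum is at most $2^{-k-1}\eps$, which is (C4).

The total duration is $\ll\eps^\sigma$. The final vorticity is the sum of the transported $\Pi\theta$ and the residue of the copy. The first is supported in $B_{1/4}$, and the second in $B_{(1/4+\eta')r}(\xi')\subset B_{1/4+\eta}$. Both have supremum $\ll\eps^{1+\sigma/2}$. This is (C5).

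Finitely many smallness conditions were imposed on $\eps_0$, and none depends on $k$. The protocol $\A_0(\eps)$ satisfies (C1)--(C5), since its only kick has size at most $\|\theta_0\|_1\le\eps$. Proposition \ref{p:main} follows by induction. \hfill$\square$

\appendix
\section{Inverse double divergence}

We use Bogovski\u\i's operator $\mathcal B$ on a ball $B$ of radius between $1$ and $2$ \cite[Section III.3]{Gal}. It maps each mean-free $g\in C_c^\infty(B)$ to a field in $C_c^\infty(B)$ with $\dv\mathcal Bg=g$ and $\|\mathcal Bg\|_{H^{m+1}}\lesssim_m\|g\|_{H^m}$.

\begin{lem}\label{l:divdiv}
If $f\in C_c^\infty(B)$ is balanced, then $f=\dv\dv S$ for a symmetric trace-free $S\in C_c^\infty(B)$ with $\|S\|_{C^3}\lesssim\|f\|_{H^3}$.
\end{lem}
\begin{proof}
The field $F=\mathcal Bf$ has mean $0$, because $\int xf=0$. Applying $\mathcal B$ to its entries and symmetrising gives a symmetric $A$ with $\dv\dv A=f$. Since $2\int\tr A=\int|x|^2f=0$, we can define $G=\mathcal B(\frac12\tr A)$. Then
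\[
S=A-\tfrac12(\tr A)\Id+\nabla G+\nabla G^{\mathsf T}-(\dv G)\Id
\]
is symmetric and trace-free, $\dv\dv S=f$, and $\|S\|_{C^3}\lesssim\|S\|_{H^5}\lesssim\|f\|_{H^3}$.
\end{proof}

\section{Biot--Savart estimates}

\begin{lem}
Let $f$ be bounded and supported in a ball $B$ of radius $r\le2$, and let $B'$ be any ball of radius $r'$. Then
\begin{equation}\label{b:basic}
\begin{gathered}
\|Kf\|_\infty\lesssim r\|f\|_\infty,\qquad\|\nabla Kf\|_p\lesssim\|f\|_p,\\
\|Kf\|_{L^1(B')}\lesssim r'\|f\|_1,\qquad\|Kf\|_{\dot H^\beta}\lesssim\|f\|_1^{1-\beta/2}\|f\|_\infty^{\beta/2},
\end{gathered}
\end{equation}
and
\begin{equation}\label{b:anti}
\int f\,Kf\cdot\nabla\varphi=0\qquad(\varphi\in\cP).
\end{equation}
If $f$ has mean zero, then
\begin{gather}
\|Kf\|_q\lesssim r^{1-2/p}\|f\|_1,\qquad\Big|\int f\varphi\Big|\lesssim\|Kf\|_q\|\nabla\varphi\|_{L^p(B)},\label{b:dual}\\
|\nabla^mKf(x)|\lesssim\operatorname{dist}(x,B)^{-2-m}\|Kf\|_q\qquad(m=0,1).\label{b:far}
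\end{gather}
If $f'$ is another such mean-free function, whose ball is at distance $R$ from $B$, then
\begin{equation}\label{b:cross}
|\langle Kf,Kf'\rangle_{\dot H^\beta}|\lesssim R^{-2-2\beta}\|Kf\|_q\|Kf'\|_q .
\end{equation}
\end{lem}
\begin{proof}
The bounds \eqref{b:basic} follow from the size of the kernel, the Calder\'on--Zygmund inequality, and the embedding $L^{2/(2-\beta)}\subset\dot H^{\beta-1}$. For \eqref{b:anti}, symmetrise the double integral and note that $\nabla\varphi(x)-\nabla\varphi(y)$ is parallel to $x-y$.

If $f$ has mean zero, we may subtract from the kernel its value at the centre of $B$. The difference has $L^q$ norm $\lesssim r^{2/q-1}$, which gives the first bound in \eqref{b:dual}. For the second, subtract from $\varphi$ its mean over $B$. Extend the result to a compactly supported $\tilde\varphi$ with $\|\nabla\tilde\varphi\|_p\lesssim\|\nabla\varphi\|_{L^p(B)}$, and use $\int f\tilde\varphi=-\int Kf\cdot\nabla^\perp\tilde\varphi$.

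Applying this bound to the kernel and its derivatives gives \eqref{b:far}. Applying it twice to $\langle Kf,Kf'\rangle_{\dot H^\beta}=c_\beta\iint|x-y|^{-2\beta}f(x)f'(y)$ gives \eqref{b:cross}.
\end{proof}

\section{Transport estimates}

\begin{lem}\label{l:transport}
Let $g$ be a component. For Lipschitz $\varphi$,
\begin{equation}\label{b:weak}
\Big|\int\varphi\,(g(t)-g(s))\Big|\le\int_s^t\!\!\int|g||u||\nabla\varphi|,
\end{equation}
and the same holds with $|g|$ in place of $g$. If $\bar g$ is Lipschitz in $(t,x)$ and compactly supported in $x$, then
\begin{equation}\label{b:strong}
\frac d{dt}\|g-\bar g\|_1\le\|\partial_t\bar g+u\cdot\nabla\bar g\|_1 .
\end{equation}
\end{lem}
\begin{proof}
Along trajectories $g$ is constant. Differentiate $\varphi$ and $\bar g$ along trajectories, integrate, and use that the flow preserves measure.
\end{proof}

\end{document}
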